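\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator*{\argmin}{arg\,min}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{\textbf{Exact Phase Transitions for Nonconvex $l_q$-Analysis
with Gaussian Measurements}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines how many Gaussian measurements $l_q$ minimization
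needs, for every $0<q\leq1$, when the sparsity is proportional to the
dimension. Recovery of all sparse signals has a sharp threshold, given
by a variational formula of Parisi type. Above it recovery is stable
and robust, and below it even exact recovery fails. The result holds
for orthonormal bases and for $l_q$-analysis with block diagonal
frames. For $q=1$ it gives the exact neighborliness threshold of a
randomly projected cross-polytope. For orthonormal bases, it implies
that decreasing $q$ strictly decreases the number of measurements
required.

We also find the threshold for recovering one signal with independent
entries of a given law. Both results rest on a multilevel Gaussian
width. With it we extend Gordon's escape theorem for arbitrary sets,
and prove that the extension is sharp for product sets, without any
convexity assumption.

\smallskip\noindent\textbf{Keywords.} Compressed sensing,
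$l_q$-analysis, Frames, Phase transition, Gaussian width, Parisi formula.
\end{abstract}

\section{Introduction}
\subsection{Background}
A basic question in compressed sensing is how many measurements a given
decoder needs. Consider data
$$y=Af+z,\qquad \|z\|_2\leq\varepsilon,$$
where, throughout the paper, $A\in\R^{m\times n}$ has independent
$\mathcal N(0,1)$ entries. Let $D\in\R^{n\times d}$ be a frame for
which $D^*f$ is exactly or nearly $s$ sparse. For $0<q\leq1$, the
$l_q$-analysis decoder is
$$\hat f\in\argmin_{\tilde f\in\R^n}\|D^*\tilde f\|_q
\quad\mbox{subject to}\quad\|A\tilde f-y\|_2\leq\varepsilon.\eqno{(P_q)}$$
The case $D=I$ is ordinary $l_q$ minimization.

The reason for taking $q<1$ is the hope of using fewer measurements.
Chartrand and Staneva \cite{CS08} proved that
$m\geq C_1(q)s+qC_2(q)s\log(n/s)$ suffices when $D=I$. Lin and Li
\cite{LL16} extended this to frames whose bounds have ratio $\kappa$,
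with the condition
$$m\geq C_1(q)\kappa^{\frac q{2-q}}s
+qC_2(q)\kappa^{\frac{2q}{2-q}}s\log(d/s).$$
See \cite{CENR11,KR13,GKM17} for $q=1$. These conditions are
sufficient, and they do not locate the point where recovery stops.

For $q=1$ and one fixed signal, that point is known
\cite{D06,DT09,ALMT14}. Recovery fails when $\ker A$ meets a certain
convex cone, and for convex cones Gordon's escape theorem \cite{G88} is
sharp. Convexity is lost if $q<1$. It is also lost if one asks for all
sparse signals at once, even when $q=1$. For the latter problem, Donoho
\cite{D06} obtained a sufficient condition from the expected number of
faces of a projected cross-polytope. For $q<1$, Wang, Xu and Tang
\cite{WXT11} found the limiting thresholds as $m/n\to1$ and bounds for
other ratios. Stojnic \cite{S13a,S13b} improved the bounds that follow
from Gordon's theorem by an exponential lifting, and put forward
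multilevel formulas, expressed through stationary points, for related
random optimization problems \cite{S23}. Replica predictions appear in
\cite{KWT09,Z17,BMS19}. To our knowledge, matching necessary and
sufficient conditions at a general ratio $m/n$ have not been proved for
either problem.

\subsection{Main contribution}
We give such conditions. A \emph{profile} is a step function $\gamma$
on $[0,1)$ taking values $0<\gamma_1<\dots<\gamma_k$ on the intervals
$[t_{l-1},t_l)$ of a partition $0=t_0<\dots<t_k=1$. Put
$$\Gamma(t)=\int_0^t\gamma,\qquad
J_\gamma(\lambda)=\int_0^1\frac{dt}{\lambda+\Gamma(t)}.$$
For a function $\varphi$ on a Euclidean space, let
$\cE_\gamma\varphi=\Phi_0(0)$, where
\begin{equation}\label{rec}
\Phi_k=\varphi,\qquad
\Phi_{l-1}(x)=\frac1{\gamma_l}\log\E\exp\left(\gamma_l
\Phi_l\big(x+\sqrt{t_l-t_{l-1}}\,g\big)\right)
\end{equation}
and $g$ is a standard Gaussian vector. The value $+\infty$ is allowed.
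For a real function $W$ on the set of profiles, define
\begin{equation}\label{crit}
\alpha^*(W)=\inf_\gamma\ \sup_{\lambda>0}\
\frac{2W(\gamma)-\Gamma(1)-\lambda}{J_\gamma(\lambda)}.
\end{equation}

Now fix any frame $D_0\in\R^{n_0\times d_0}$. For $e\subset[d_0]$ and
$h,x\in\R^{n_0}$, set
\begin{align}
\delta_e(h)&=\inf\left\{\|D_0^*(v+h)\|_q^q-\|D_0^*v\|_q^q:\
\supp(D_0^*v)\subset e\right\},\nonumber\\
\varphi_{a,b,c}(x)&=\sup_{h,e}\left\{\la x,h\ra-\frac a2\|h\|_2^2
-b\,\delta_e(h)-c|e|\right\},\nonumber\\
W_{q,\rho}(\gamma)&=\inf_{a,b,c\geq0}\left\{\frac a2+c\rho
+\frac1{n_0}\cE_\gamma\varphi_{a,b,c}\right\},
\qquad\alpha_q(\rho)=\alpha^*(W_{q,\rho}).\label{strong}
\end{align}

\begin{thm}\label{main}
Let $0<q\leq1$ and $D=\mathrm{diag}(D_0,\dots,D_0)\in\R^{n\times d}$.
Suppose that $n\to\infty$, $s/n\to\rho\in(0,1)$ and
$m/n\to\alpha\in(0,1)$. There are $c,C>0$, independent of $n$, such
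that for large $n$ the following holds with probability at least
$1-e^{-cn}$.
\begin{enumerate}
\item[(i)] If $\alpha>\alpha_q(\rho)$, then for all $f\in\R^n$ and all
$\|z\|_2\leq\varepsilon$, every solution of $(P_q)$ satisfies
$$\|\hat f-f\|_2\leq C\frac{\|D^*f-(D^*f)_{[s]}\|_q}{s^{1/q-1/2}}
+C\frac{\varepsilon}{\sqrt m}.$$
\item[(ii)] If $\alpha<\alpha_q(\rho)$, then some $f$ with
$\|D^*f\|_0\leq s$ is not a solution of $(P_q)$ for $y=Af$ and
$\varepsilon=0$.
\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}
\item The choice $D_0=1$ gives ordinary $l_q$ minimization and, by
rotation invariance, every orthonormal basis. The recursion is then one
dimensional, with
$$\varphi_{a,b,c}(x)=\sup_{h\in\R}\left\{xh-\frac a2h^2
+\max\big(b|h|^q-c,\,-b|h|^q\big)\right\}.$$
\item For $D_0=1$ and $q=1$, recovery of all $s$ sparse signals is
equivalent to central $s$-neighborliness of the image of the
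cross-polytope under $A$ \cite{D06}. Thus $\alpha_1(\rho)$ is the exact
threshold for this property.
\item Each profile gives an upper bound for the threshold. The limit
$\gamma\to0$ gives Gordon's bound, and constant profiles give lifted
bounds of the kind in \cite{S13a,S13b}. By (ii), the infimum over all
profiles cannot be improved.
\end{enumerate}
\end{rem}

The advantage of a smaller exponent, seen in \cite{CS08,LL16} in the
sufficient conditions, holds strictly for the true thresholds.

\begin{corollary}\label{strict}
Let $D_0=1$ and $0<q<q'\leq1$. If $\alpha_q(\rho)<1$, then
$\alpha_q(\rho)<\alpha_{q'}(\rho)$.
\end{corollary}

The proofs are organized around the following notion.

\begin{definition}[Cascade width]
The cascade width of a bounded set $T\subset\R^n$ with profile $\gamma$
is $w_\gamma(T)=\cE_\gamma\big[\sup_{h\in T}\la\cdot,h\ra\big]$.
\end{definition}

For a set $T$ on a sphere, Gordon's theorem says that $\ker A$ misses
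$T$ if the Gaussian width of $T$ is smaller than that of a sphere of
the same radius in $\R^m$. In Section 2 we show that, asymptotically,
any one cascade width may be used in this comparison. We also show that
for product sets the comparison is necessary as well.

The method comes from mean field spin glasses. Sufficiency uses an
interpolation in the manner of Guerra \cite{G03}, with a Poisson number
of rows as in \cite{FL03} and a cascade external field as in
\cite{M21}. Necessity follows the cavity scheme of Aizenman, Sims and
Starr \cite{ASS03}. Both use Panchenko's ultrametricity theorem
\cite{P13a}. Two facts particular to the energy $\|Ah\|_2^2$ make the
bounds meet. After a rotation, new columns of $A$ interact with only
boundedly many rows. Moreover, the effect of a row can be compared
exactly with the cascade width of a sphere (Lemmas \ref{quad} and
\ref{rearr}).

\subsection{Recovery of a random signal}
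Numerical experiments usually draw one signal at random. Let $D=I$, and
let the entries of $f$ be independent copies of a random variable $X$,
independent of $A$. For $r>0$ put
\begin{equation}\label{weak}
W_r(\gamma)=\inf_{a,b\geq0}\left\{\frac a2+\E_X\,\cE_\gamma\left[
\sup_{h\in\R}\Big\{xh-\frac a2h^2-b\big(|X+rh|^q-|X|^q\big)\Big\}
\right]\right\},
\end{equation}
where $\cE_\gamma$ acts on the variable $x$. Our second result is
proved in Section 3.

\begin{thm}\label{random}
Let $0<q<1$, $\E|X|^q<\infty$ and $\rho=\mathbb P(X\neq0)\in(0,1)$. Set
$$\alpha_{q,X}=\max\Big\{\rho,\ \sup_{r>0}\alpha^*(W_r)\Big\}.$$
Suppose that $y=Af$, $\varepsilon=0$ and $m/n\to\alpha\in(0,1)$. With
probability tending to one, $f$ is the unique solution of $(P_q)$ if
$\alpha>\alpha_{q,X}$, and $f$ is not a solution if
$\alpha<\alpha_{q,X}$.
\end{thm}

\subsection{Notation}
We write $[d]=\{1,\dots,d\}$ and
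$\Sp_n=\{h\in\R^n:\|h\|_2=\sqrt n\}$. The vector $x_{[s]}$ keeps the
$s$ largest entries of $x$ in magnitude, and $x_\Omega$ keeps those
indexed by $\Omega$. For matrices $\|\cdot\|$ is the operator norm.
Inequalities between a vector and a number hold entrywise. The
\emph{overlap} of $\sigma,\sigma'\in\Sp_n$ is
$R(\sigma,\sigma')=\la\sigma,\sigma'\ra/n$. Constants $c,C$ do not
depend on $n$, and dimensions may run through any infinite set of
integers. We use Gaussian concentration and the standard bounds on the
extreme singular values of $A$ without further comment.

\section{Sparse recovery via $l_q$-analysis}
In this section we prove Theorem \ref{main}. We first record some
properties of $\cE_\gamma$. By \eqref{rec}, it is monotone and convex,
commutes with the addition of constants, and is additive on sums of
functions of disjoint sets of coordinates. Also
$\cE_\gamma\varphi\geq\E\varphi(g)$, and
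$\cE_\gamma[K\varphi]=K\cE_{K\gamma}\varphi$ for $K>0$. For Lipschitz
$\varphi$ we have Guerra's estimate \cite{G03}
\begin{equation}\label{lip}
|\cE_\gamma\varphi-\cE_{\gamma'}\varphi|\leq
\tfrac12\mathrm{Lip}(\varphi)^2\|\gamma-\gamma'\|_{L^1},
\end{equation}
also for $\gamma'=0$ with $\cE_0\varphi=\E\varphi(g)$. Indeed,
\eqref{rec} solves
$\partial_t\Phi+\frac12(\Delta\Phi+\gamma\|\nabla\Phi\|_2^2)=0$ with
$\|\nabla\Phi\|_2\leq\mathrm{Lip}(\varphi)$, and \eqref{lip} follows
from the maximum principle.

Let $Q$ be a joint law of vectors $g_1,\dots,g_k$, and put
$B=\sum_lg_l$. Its cost is
$$I_\gamma(Q)=\sum_{l=1}^k\frac1{\gamma_l}\,\E_Q\,\mathrm{KL}\Big(
Q(g_l\in\cdot\mid g_1,\dots,g_{l-1})\ \Big\|\
\mathcal N\big(0,(t_l-t_{l-1})I\big)\Big).$$
The Gibbs variational principle, applied at each step of \eqref{rec},
gives for Lipschitz $\varphi$
\begin{equation}\label{gibbs}
\cE_\gamma\varphi=\max_Q\{\E_Q\varphi(B)-I_\gamma(Q)\}.
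\end{equation}

\subsection{Recovery results based on cascade widths}
The normalized width of the comparison sphere is represented by
$$\cS_\alpha(\gamma)=\frac12\min_{\lambda>0}
\{\Gamma(1)+\lambda+\alpha J_\gamma(\lambda)\}.$$
The minimum exists because $J_\gamma(0+)=\infty$. Shifting $\lambda$ by
$\|\gamma-\gamma'\|_{L^1}$ shows that $\cS_\alpha$ is $1$-Lipschitz on
$L^1$. It is concave, hence continuous, in $\alpha>0$. So for
$\alpha>0$, \eqref{crit} gives
\begin{equation}\label{equiv}
\alpha>\alpha^*(W)\quad\Longleftrightarrow\quad
W(\gamma)<\cS_\alpha(\gamma)\ \mbox{ for some profile }\gamma.
\end{equation}

\begin{thm}\label{escape}
Let $T_n\subset\Sp_n$ and $m/n\to\alpha\in(0,1)$. Suppose that for some
profile $\gamma$ and some $\epsilon>0$,
$$w_\gamma(T_n)\leq n(\cS_\alpha(\gamma)-\epsilon)
\quad\mbox{for all large }n.$$
Then there is $c=c(\alpha,\gamma,\epsilon)>0$ such that, for large $n$,
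$\inf_{h\in T_n}\|Ah\|_2\geq cn$ with probability at least $1-e^{-cn}$.
\end{thm}

\begin{thm}\label{capture}
Let $T_L\subset\Sp_L$ and $\alpha\in(0,1)$. Suppose that
$$\liminf_{L\to\infty}w_\gamma(T_L)/L\geq\cS_\alpha(\gamma)
\quad\mbox{for every profile }\gamma.$$
Given $\epsilon>0$, the following holds for each sufficiently large
$L$. If $n=LN$, $N\to\infty$ and $m/n\to\alpha$, then
$\inf_{h\in(T_L)^N}\|Ah\|_2<\epsilon n$, except with probability
exponentially small in $n$.
\end{thm}

The proofs are postponed to Subsection 2.4. The first theorem needs no
structure, and so applies at once to every frame.

\begin{corollary}\label{frames}
For arbitrary frames $D\in\R^{n\times d}$, let $T_n$ consist of the
vectors $\sqrt n\,h/\|h\|_2$, $h\neq0$, such that
$\|D^*(f+h)\|_q\leq\|D^*f\|_q$ for some $f$ with $\|D^*f\|_0\leq s$.
Under the assumptions of Theorem \ref{escape}, with probability tending
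to one, noiseless $(P_q)$ recovers all $f$ with $\|D^*f\|_0\leq s$.
\end{corollary}

\subsection{Gaussian measurements and separable constraints}
We next compute the threshold for sets defined by sums. Let
$X,X_1,X_2,\dots$ be independent real variables of the same law,
independent of $A$, with $\E|X|^q<\infty$. Let $U$ be uniform on
$[0,1]$ and independent of $X$. Let $\phi(X,h,e)$ be a vector valued
function of $X\in\R$, $h\in\R^{n_0}$ and $e$ in a finite set. We
assume:
\begin{enumerate}
\item[(H1)] $\|\phi(X,0,e)\|_2\leq C$ and
$\|\phi(X,h,e)-\phi(X',h',e)\|_2\leq C(|X-X'|^q+\|h-h'\|_2^q)$.
\item[(H2)] Some function $(h,e)$ of $(X,U)$, with $h$ bounded,
satisfies $\E\|h\|_2^2<n_0$ and $\E\phi(X,h,e)<0$.
\end{enumerate}
Define
\begin{align*}
\varphi_{a,b,X}(x)&=\sup_{h,e}\left\{\la x,h\ra-\frac a2\|h\|_2^2
-\la b,\phi(X,h,e)\ra\right\},\\
W_\phi(\gamma)&=\inf_{a\geq0,\,b\geq0}\left\{\frac a2
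+\frac1{n_0}\E\,\cE_\gamma\varphi_{a,b,X}\right\}.
\end{align*}
For $n=n_0N$, write $h=(h_1,\dots,h_N)$ with $h_i\in\R^{n_0}$, and let
$$T_n(\epsilon)=\Big\{h\in\Sp_n:\ \frac1N\sum_{i=1}^N\phi(X_i,h_i,e_i)
\leq\epsilon\ \mbox{ for some }e_1,\dots,e_N\Big\}.$$

\begin{lemma}[Widths with a margin]\label{width}
If $0<\alpha<\alpha^*(W_\phi)$, there is $\epsilon>0$ such that, almost
surely, $\liminf_nw_\gamma(T_n(-\epsilon))/n\geq\cS_\alpha(\gamma)$ for
all profiles $\gamma$.
\end{lemma}

\begin{proof}
Fix $\gamma$. A \emph{strategy} consists of a law $Q_{X,U}$ of
$g_1,\dots,g_k\in\R^{n_0}$ with finite expected cost, and a function
$(h,e)$ of $(X,U,g_1,\dots,g_k)$ with $h$ bounded. Its value is
$\mathsf v=\E[\la B,h\ra-I_\gamma(Q_{X,U})]$. Since $U$ can be used to
mix strategies, the triples $(\mathsf v,\E\|h\|_2^2,\E\phi)$ form a
convex set. Restrict the supremum defining $\varphi_{a,b,X}$ to
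$\|h\|_2\leq M$, apply \eqref{gibbs}, and let $M\to\infty$. Monotone
convergence gives
$$\sup_{\rm strategies}\left\{\mathsf v-\frac a2\E\|h\|_2^2
-\la b,\E\phi\ra\right\}=\E\,\cE_\gamma\varphi_{a,b,X}.$$
Condition (H2) is Slater's condition, so Lagrange duality yields
\begin{equation}\label{dual}
\sup\{\mathsf v:\ \E\|h\|_2^2<n_0,\ \E\phi<0\}=n_0W_\phi(\gamma).
\end{equation}

We need a margin that does not depend on $\gamma$. Modify the function
in (H2) on an independent event of small probability $p$, using there a
vector of norm $O(p^{-1/2})$, so that $\E\|h\|_2^2=n_0$. This changes
$\E\phi$ by $O(p^{1-q/2})$, and so keeps it negative. Shift each
Gaussian $g_l$ by $\gamma_l(t_l-t_{l-1})h$. The resulting strategy has
value $n_0\Gamma(1)/2$.

Choose $\theta\in(0,1)$ with
$\alpha'=\alpha/(1-\theta)^2<\alpha^*(W_\phi)$. Then
$W_\phi\geq\cS_{\alpha'}$ by \eqref{equiv}. Since
$J_\gamma(\lambda)\geq(1-\theta)J_\gamma((1-\theta)\lambda)$,
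$$(1-\theta)\cS_{\alpha'}(\gamma)+\theta\,\Gamma(1)/2\geq\cS_\alpha(\gamma).$$
Mix the last strategy, with weight $\theta$, and a nearly optimal
strategy in \eqref{dual}. For any $\eta>0$ this gives a strategy with
$$\E\|h\|_2^2<n_0,\qquad\E\phi\leq-2\epsilon,\qquad
\mathsf v\geq n_0(\cS_\alpha(\gamma)-\eta),$$
where $\epsilon>0$ depends on neither $\gamma$ nor $\eta$.

Use this strategy independently at the sites $i<N$, and the unshifted
Gaussian law at site $N$. Let $Q$ be the product law given all
$(X_i,U_i)$. For almost every sequence $(X_i,U_i)$, the strong law and
Chebyshev's inequality show that, with $Q$-probability $1-o(1)$,
$$\sum_{i<N}\|h_i\|_2^2\leq n,\qquad
\frac1N\sum_{i<N}\phi(X_i,h_i,e_i)\leq-\frac32\epsilon.$$
On this event choose $h_N$ so that $h\in\Sp_n$ and
$\la B_N,h_N\ra\geq0$. By (H1), $h\in T_n(-\epsilon)$ for large $n$.
Hence
$$\sup_{u\in T_n(-\epsilon)}\la B,u\ra\geq\sum_{i<N}\la B_i,h_i\ra.$$
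Off the event, both sides are $O(\sqrt n\|B\|_2)$. Finite expected cost
implies $\E_Q\|B\|_2^2=O(n)$, so this part contributes $o(n)$ to the
expectation. By \eqref{gibbs},
$w_\gamma(T_n(-\epsilon))\geq N\mathsf v-o(n)$. Finally let $\eta\to0$,
and pass from a countable dense set of profiles to all profiles by
\eqref{lip}.
\end{proof}

\begin{lemma}[Threshold for separable constraints]\label{sep}
Let $m/n\to\alpha\in(0,1)$. There is $\epsilon>0$ such that, with
probability tending to one:
\begin{enumerate}
\item[(i)] if $\alpha>\alpha^*(W_\phi)$, then $\|Ah\|_2\geq\epsilon n$
for all $h\in T_n(\epsilon)$;
\item[(ii)] if $\alpha<\alpha^*(W_\phi)$, then
$\frac1N\sum_i\phi(X_i,h_i,e_i)\leq-\epsilon/2$ for some $h\in\ker A$
and some $e_1,\dots,e_N$.
\end{enumerate}
If $X$ is constant, the exceptional probability is exponentially small.
\end{lemma}

\begin{proof}
(i) For $h\in T_n(\epsilon)$ and $a,b\geq0$,
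$$\la x,h\ra\leq\frac{an}2+N\epsilon\|b\|_1+\sum_i\varphi_{a,b,X_i}(x_i).$$
Apply $\cE_\gamma$ and the strong law. Almost surely,
$$\limsup_n\frac{w_\gamma(T_n(\epsilon))}n\leq
\frac a2+\frac1{n_0}\E\,\cE_\gamma\varphi_{a,b,X}+\epsilon\|b\|_1.$$
By \eqref{equiv}, the right side is less than $\cS_\alpha(\gamma)$ for
suitable $\gamma,a,b$ and small $\epsilon$. Apply Theorem \ref{escape}
conditionally on the $X_i$, and decrease $\epsilon$ if necessary.

(ii) Take $\epsilon$ from Lemma \ref{width}. Fix one realization
$x_1,x_2,\dots$ for which that lemma holds, and whose empirical laws
converge to the law of $X$ in the transport distance with cost
$|x-x'|^q$. Let $T_L$ be the corresponding set $T_L(-\epsilon)$.
Given $\eta>0$, fix $L$ so large that Theorem \ref{capture} applies
with accuracy $\eta$, and the empirical law of $x_1,\dots,x_{L/n_0}$ is
within $\eta$ of the law of $X$.

Discard fewer than $L$ coordinates, putting $h=0$ there, so that the
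remaining dimension is divisible by $L$. With probability tending to
one, the remaining $X_i$ can be permuted to match repetitions of
$(x_1,\dots,x_{L/n_0})$ at average cost at most $2\eta$. The
permutation is independent of $A$. Theorem \ref{capture} and (H1) now
give $h$ and $e_i$ with
$$\|Ah\|_2\leq\eta n,\qquad
\frac1N\sum_i\phi(X_i,h_i,e_i)\leq-\epsilon+C\eta+o(1).$$
Since $\alpha<1$, the smallest singular value of $A$ is at least
$c\sqrt n$. Projection onto $\ker A$ therefore moves $h$ by at most
$C\eta\sqrt n$, and changes the average by at most $C\eta^q$. These
constants do not depend on $L$, so a small $\eta$ completes the proof.
If $X$ is constant, no matching is needed, and all the events used have
exponentially small complements.
\end{proof}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{strict}}
\begin{proof}[Proof of Theorem \ref{main}]
Take $X=0$ and $\phi(h,e)=(\delta_e(h),\,|e|-\rho n_0)$, so that
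$W_\phi=W_{q,\rho}$. Condition (H1) holds because $\delta_e(0)=0$ and
$|\delta_e(h)-\delta_e(h')|\leq\|D_0^*(h-h')\|_q^q$. For (H2), choose a
fixed unit vector $h$ and $e=[d_0]$ with small probability, and
$(0,\emptyset)$ otherwise. This works because
$\delta_{[d_0]}(h)=-\|D_0^*h\|_q^q<0$.

If $\alpha<\alpha_q(\rho)$, Lemma \ref{sep} gives $h\in\ker A$ and sets
$e_i$ with $\sum_i\delta_{e_i}(h_i)<0$ and, for large $n$,
$\sum_i|e_i|\leq s$. Let $f_i$ nearly attain the infimum defining
$\delta_{e_i}(h_i)$. Then $\|D^*f\|_0\leq s$ and
$\|D^*(f+h)\|_q<\|D^*f\|_q$. This proves (ii).

Let $\alpha>\alpha_q(\rho)$, and assume the event in Lemma
\ref{sep}(i). Given $f$, let the sets $e_i$ index the $s$ largest
entries of $D^*f$, and put $\Delta=\|D^*f-(D^*f)_{[s]}\|_q^q$. Let
$f_i'$ be the orthogonal projection of $f_i$ onto
$\{v:\supp(D_0^*v)\subset e_i\}$. The map $v\mapsto(D_0^*v)_{e_i^c}$ is
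injective on the orthogonal complement of this subspace. As there are
only finitely many possible $e_i$, we get
$\|D^*(f-f')\|_q^q\leq C\Delta$. For $h=\hat f-f$, minimality and the
triangle inequality for $\|\cdot\|_q^q$ give
$$\sum_i\delta_{e_i}(h_i)\leq\|D^*(f'+h)\|_q^q-\|D^*f'\|_q^q\leq2C\Delta.$$
Suppose that $h\neq0$ and let $u=\sqrt n\,h/\|h\|_2$. If
$u\in T_n(\epsilon)$, then
$\|h\|_2\leq\|Ah\|_2/(\epsilon\sqrt n)\leq2\varepsilon/(\epsilon\sqrt n)$.
Otherwise, since $s/N-\rho n_0\leq\epsilon$ for large $n$, we have
$\sum_i\delta_{e_i}(u_i)>\epsilon N$. Each $\delta_e$ is homogeneous of
degree $q$, so $\epsilon N(\|h\|_2/\sqrt n)^q\leq2C\Delta$. Either
alternative implies (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{strict}]
Put $\alpha_0=\alpha_q(\rho)$. Recovery requires $m\geq s$, so
$\alpha_0\geq\rho$. Let $A$ have $\lfloor(\alpha_0+\eta)n\rfloor$ rows,
and let $A_1$ consist of the first $\lfloor(\alpha_0-\eta)n\rfloor$.
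All assertions below hold with probability tending to one, with
constants independent of the small number $\eta$.

We claim that for some $\epsilon>0$, every $h\in\Sp_n\cap\ker A_1$ has,
for every $t$, at least $\epsilon n$ entries at distance at least
$\epsilon$ from $\{0,t,-t\}$. If not, $h/\sqrt n$ is within $\epsilon$
of the span of a vector in $\{0,\pm1\}^n$ and at most $\epsilon n$
coordinate vectors. There are at most $6^n$ such spans, and the unit
sphere of each has an $\epsilon$-net of size
$(3/\epsilon)^{\epsilon n+1}$. Some net point $v$ would satisfy
$\|A_1v\|_2\leq C\epsilon\sqrt n$. For fixed $v$ this has probability
at most $(C'\epsilon)^{\alpha_0n/2}$, so a union bound proves the claim.

By Theorem \ref{main}(ii), some $h\in\Sp_n\cap\ker A_1$, chosen using
only $A_1$, satisfies $\|h_\Omega\|_q^q\geq\|h_{\Omega^c}\|_q^q$, where
$\Omega$ indexes its $s$ largest entries. Let
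$t=\min_{i\in\Omega}|h_i|\leq\sqrt{n/s}$. By the claim,
$$\|h_\Omega\|_{q'}^{q'}-\|h_{\Omega^c}\|_{q'}^{q'}
\geq\sum_i|h_i|^q\big||h_i|^{q'-q}-t^{q'-q}\big|\geq cn.$$
The other rows are independent of $h$, so
$\|Ah\|_2\leq2\sqrt\eta\,n$. Projection onto $\ker A$ changes the left
side by at most $C\eta^{q'/2}n$. For small $\eta$ it stays positive.
The projected vector, restricted to $\Omega$, is then not recovered by
$(P_{q'})$. Hence $\alpha_{q'}(\rho)\geq\alpha_0+\eta$.
\end{proof}

\subsection{Proofs of Theorems \ref{escape} and \ref{capture}}
We first state the facts that we quote from spin glass theory. For a
profile $\zeta<1$ with partition $t_0<\dots<t_k$, let $\mu_\zeta$ be
the law on $[0,1]$ whose distribution function on $[0,1)$ is $\zeta$.
Let $(v_\omega)_{\omega\in\mathbb N^k}$ be the random probability
weights of the Ruelle cascade with parameters $\zeta_1,\dots,\zeta_k$.
Put $\tau(\omega,\omega')=t_l$, where $l$ is the length of the common
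initial segment of $\omega$ and $\omega'$. Let $z(\omega)$ be centered
Gaussian vectors, independent of the weights, with independent
coordinates of covariance $\tau$.

Call $\varphi$ \emph{admissible} if it is continuous and
$-C(1+\|x\|_2^2)\leq\varphi(x)\leq C$. A random array
$(R_{ll'})_{l,l'\geq1}$ satisfies the \emph{Ghirlanda--Guerra
identities} if, for all $j\geq2$, $p\geq1$ and all bounded functions
$F$ of $(R_{ll'})_{l,l'\leq j}$,
\begin{equation}\label{GG}
j\,\E[FR_{1,j+1}^p]=\E F\,\E R_{12}^p+\sum_{l=2}^j\E[FR_{1l}^p].
\end{equation}

\begin{lemma}[Known facts on cascades]\label{facts}
\begin{enumerate}
\item[(a)] For Lipschitz or admissible $\varphi$, the variable
$\log\sum_\omega v_\omega e^{\varphi(z(\omega))}$ has mean
$\cE_\zeta\varphi$, and variance bounded in terms of $\zeta$ alone. If
$\omega,\omega'$ are sampled independently with weights proportional to
$v_\omega e^{\varphi(z(\omega))}$, the unconditional law of
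$\tau(\omega,\omega')$ is $\mu_\zeta$.
\item[(b)] Let $(R_{ll'})$ be a random positive semidefinite array with
unit diagonal, whose law is invariant under finite permutations of the
indices. If it satisfies \eqref{GG}, it is a limit in law of arrays
$(\tau(\omega^l,\omega^{l'}))$ formed from independent samples of
Ruelle cascades.
\end{enumerate}
\end{lemma}

Part (a) is the invariance of cascades under reweighting; see
\cite[Chapters 2 and 4]{P13} and \cite{PT07}. Part (b) combines
ultrametricity \cite{P13a} with Talagrand's positivity principle and
the fact that the law of $R_{12}$ determines the array
\cite[Section 2.4]{P13}.

Let $\Sigma\subset\Sp_n$ be finite, and let $H$ be a random function on
$\Sigma$. Independently of $H$, take independent centered Gaussian
fields $g_p$ with covariances $R^p$, $p\geq1$. For
$\xi\in[0,3]^{\mathbb N}$ set
$$P_n(\sigma)=n^{1/3}\sum_{p\geq1}2^{-p}\xi_pg_p(\sigma),\qquad
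Z=\sum_{\sigma\in\Sigma}e^{H(\sigma)+P_n(\sigma)}.$$
By Jensen's inequality, the perturbation $P_n$ changes $\E\log Z$ by
$O(n^{2/3})$. Let $\cG$ denote the average over independent samples
$\sigma^1,\sigma^2,\dots$ with weights $e^{H+P_n}/Z$, and let
$R_{ll'}=R(\sigma^l,\sigma^{l'})$. We write $Y(\sigma)=G\sigma/\sqrt n$,
where $G$ is a further independent standard Gaussian matrix with a
fixed number of rows. The next lemma is a uniform version of a standard
argument \cite[Chapter 3]{P13}.

\begin{lemma}[Reduction to a cascade]\label{reduce}
Fix $C_0,\eta>0$ and finitely many admissible functions. For all $n$
larger than a number depending only on these data, the following holds.
Suppose that $\Var\log Z\leq C_0n$ for all $\xi\in[0,3]^{\mathbb N}$.
If $\xi$ is uniform on $[1,2]^{\mathbb N}$, then with probability at
least $1-\eta$ there is a profile $\zeta<1$ such that
\begin{equation}\label{cav}
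\big|\E\log\cG(e^{\varphi(Y(\sigma))})-\cE_\zeta\varphi\big|\leq\eta
\end{equation}
for each given $\varphi$, and the law of $R_{12}$ under $\E\cG$ is
within Wasserstein distance $\eta$ of $\mu_\zeta$. Here $\E$ is taken
with $\xi$ fixed.
\end{lemma}

\begin{proof}
Fix $p$, put $\kappa=2^{-p}n^{1/3}$, and view $\Theta=\log Z$ as a
convex function of $\xi_p$. We have $\Theta'=\kappa\cG g_p$ and
$\Theta''=\kappa^2\cG(g_p-\cG g_p)^2$. Gaussian integration by parts
gives $0\leq\E\Theta'\leq6\kappa^2$. Hence
$\int_1^2\E\cG(g_p-\cG g_p)^2d\xi_p\leq6$. Comparing derivatives of
convex functions with difference quotients of step $y=n^{-1/12}$ gives
$$\int_1^2\E|\Theta'-\E\Theta'|\,d\xi_p
\leq12\kappa^2y+3\sqrt{C_0n}/y=o(\kappa^2).$$
Thus $\E\cG|g_p-\E\cG g_p|=o(\kappa)$ on average over $\xi$. Now
integrate by parts in $\E\cG(Fg_p(\sigma^1))-\E\cG F\;\E\cG g_p$ and
divide by $\kappa\xi_p$. Since $R_{11}=1$, this gives \eqref{GG} under
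$\E\cG$, with an error whose average over $\xi$ tends to zero.

Next, $\E\log\cG(e^{\varphi(Y)})$ is a continuous function of the law
of the overlap array. Indeed, $\cG(e^{\varphi(Y)})$ is bounded, and
each of its moments is the mean of a bounded continuous function of
finitely many overlaps. Its logarithm is uniformly integrable, because
it lies between $-C(1+\cG\|Y\|_2^2)$ and $C$. The same argument applies
to cascades, with $z$ in place of $Y$.

If the lemma failed along a sequence $n\to\infty$, we could choose
values of $\xi$ at which its conclusion fails, while the errors in
\eqref{GG} tend to zero for all $j,p$ and all monomials $F$. A
subsequence of the overlap arrays converges in law, and Lemma
\ref{facts}(b) applies to the limit. By continuity and Lemma
\ref{facts}(a), a cascade close enough to this limit satisfies the
conclusion for large $n$. This is a contradiction.
\end{proof}

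For $\beta>0$ and a profile $\zeta$, put
$$\chi(t)=\frac1\beta+\int_t^1\zeta,\qquad
V_\beta(\zeta)=-\frac12\int_0^1\frac{dt}{\chi(t)}\in[-\beta/2,0].$$

\begin{lemma}[Quadratic weights]\label{quad}
On $\R^L$ we have $\cE_\zeta[-\beta\|x\|_2^2/2]=LV_\beta(\zeta)$. If
$\zeta<1$ and $0<\alpha<1$, there are $K\in(0,\beta]$ and a profile
$\gamma\leq\beta$ such that, for every finite $\Sigma\subset\Sp_L$,
\begin{equation}\label{key}
\cE_\zeta\Big[\log\sum_{u\in\Sigma}e^{-\beta\|x-\sqrt\alpha u\|_2^2/2}\Big]
\geq(1-\alpha)LV_\beta(\zeta)
+K\big(w_\gamma(\Sigma)-L\cS_\alpha(\gamma)\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $\chi_l=\chi(t_l)$, so that
$\chi_{l-1}=\chi_l+\zeta_l(t_l-t_{l-1})$. Weight the law of
$y\sim\mathcal N(x,(t_l-t_{l-1})I)$ by
$\exp(-\zeta_l\|y\|_2^2/(2\chi_l))$. Completing the square shows that
the total mass is
$$\exp\Big(-\frac{\zeta_l\|x\|_2^2}{2\chi_{l-1}}
-\frac{\zeta_lL}2\int_{t_{l-1}}^{t_l}\chi^{-1}\Big).$$
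Under the normalized weighted law, $y/\chi_l$ is Gaussian with mean
$x/\chi_{l-1}$ and covariance $(\int_{t_{l-1}}^{t_l}\chi^{-2})I$. Put
$\Pi=\int_0^1\chi^{-2}$, $r(t)=\Pi^{-1}\int_0^t\chi^{-2}$ and
$\tilde\zeta(r(t))=\zeta(t)$. Backward induction in \eqref{rec} gives,
for Lipschitz $\psi$,
\begin{equation}\label{tilt}
\cE_\zeta\big[-\tfrac\beta2\|x\|_2^2+\psi(\beta x)\big]
=LV_\beta(\zeta)+\cE_{\tilde\zeta}\big[\psi(\sqrt\Pi\,x)\big].
\end{equation}
The case $\psi=0$ is the first assertion.

Let $K=\sqrt{\alpha\Pi}\leq\beta$ and $\gamma=K\tilde\zeta$. Bound the
sum in \eqref{key} from below by its largest term, and use \eqref{tilt}
with $\psi=\sqrt\alpha\max_{u\in\Sigma}\la\cdot,u\ra$. The left side of
\eqref{key} is then at least
$LV_\beta(\zeta)-\alpha\beta L/2+Kw_\gamma(\Sigma)$.

It remains to show that
$K\cS_\alpha(\gamma)=\alpha\beta/2-\alpha V_\beta(\zeta)$. Since
$\chi'=-\zeta$, we have
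$K\Gamma(r(t))=\alpha(\chi(t)^{-1}-\chi(0)^{-1})$. The substitution
$K\lambda=\alpha(\mu+\chi(0)^{-1})$ gives
$$K\cS_\alpha(\gamma)=\frac\alpha2\min_{\mu>-1/\chi(0)}
\Big\{\beta+\mu+\int_0^1\frac{dt}{\chi(1+\mu\chi)}\Big\}.$$
As $(1+\mu\chi)^{-1}\geq1-\mu\chi$, the minimum is attained at $\mu=0$.
This is the required identity.
\end{proof}

\begin{lemma}[Comparison of two profiles]\label{rearr}
For all profiles $\zeta,\gamma$ and all $\alpha,\beta>0$,
$$\frac1\beta+\int_0^1\!\!\int_0^1\max\{\zeta(t),\gamma(r)\}\,dt\,dr
-2\alpha V_\beta(\zeta)\geq2\cS_\alpha(\gamma).$$
\end{lemma}

\begin{proof}
Let $\Lambda$ be the sum of the first two terms, and put
$\lambda=\Lambda-\Gamma(1)>0$. It suffices to prove that
$J_\gamma(\lambda)\leq\int_0^1\chi^{-1}$.

List the values taken by either profile as $x_1<\dots<x_k$. Let $a_l$
and $b_l$ be the lengths of $\{\zeta\leq x_l\}$ and
$\{\gamma\leq x_l\}$, with $a_0=b_0=0$. Write $\Delta_l$ for the
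increment from $l-1$ to $l$. Then
$\Lambda=1/\beta+\sum_lx_l\Delta_l(ab)$. Put $p_l=\chi(a_l)$,
$r_l=\lambda+\Gamma(b_l)$ and $y_l=p_lr_l$. Direct integration gives
$$J_\gamma(\lambda)-\int_0^1\chi^{-1}=\sum_l\frac{\Delta_l\log y}{x_l}.$$
From $\Delta_lp=-x_l\Delta_la$ and $\Delta_lr=x_l\Delta_lb$ we get
$\Delta_ly/x_l=\Delta_l(pb-ra)+x_l\Delta_l(ab)$. Since $a_k=b_k=1$,
$p_k=1/\beta$ and $r_k=\Lambda$, summation gives
$\sum_l\Delta_ly/x_l=0$. Let $\psi_l=\log(y_l/y_0)-y_l/y_0+1$. Then
$\psi_l\leq0$ and $\psi_0=0$, so
$$\sum_l\frac{\Delta_l\log y}{x_l}=\sum_l\frac{\Delta_l\psi}{x_l}
=\frac{\psi_k}{x_k}+\sum_{l<k}\psi_l\Big(\frac1{x_l}-\frac1{x_{l+1}}\Big)
\leq0.$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{escape}]
Fix a large $K>\max(1,\max\gamma)$ and let $\beta=K^2$. Choose a
$(\sqrt n/\beta)$-net $\Sigma\subset T_n$ with
$|\Sigma|\leq(3\beta)^n$. Take a cascade with profile $\gamma/K$ and
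fields $z(\omega)\in\R^n$. For $0\leq\theta\leq1$, let $A_\theta$ be an
independent standard Gaussian matrix whose number of rows is Poisson
with mean $(1-\theta)m$. Define
$$Z_\theta=\sum_{\sigma\in\Sigma}\sum_\omega v_\omega\exp\Big(
-\frac\beta{2n}\|A_\theta\sigma\|_2^2
+K\sqrt\theta\,\la z(\omega),\sigma\ra+P_n(\sigma)\Big),$$
and let $F(\theta)=n^{-1}\E_\xi\E\log Z_\theta$, with $\xi$ uniform on
$[1,2]^{\mathbb N}$.

We check that $\Var\log Z_\theta=O(n)$, uniformly in $\theta$ and
$\xi\in[0,3]^{\mathbb N}$. Given $A_\theta$ and $P_n$, the variance is
$O(1)$ by Lemma \ref{facts}(a). The conditional mean has gradient at
most $\beta\|A_\theta\|$ in the entries of $A_\theta$, and $O(n^{1/3})$
in the standard Gaussian variables defining $P_n$. By the Gaussian
Poincar\'e inequality these contribute $O(n)$. Finally, one more row
changes $\E\log Z_\theta$ by a number in $[-\beta/2,0]$, so the Poisson
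variable contributes $O(n)$. Thus Lemma \ref{reduce} applies to the
$\sigma$ marginal of the weights in $Z_\theta$.

Differentiation of the Poisson law and Gaussian integration by parts give
$$F'(\theta)=\E_\xi\Big[-\frac mn\E\log\cG\big(e^{-\beta Y^2/2}\big)
+\frac{K^2}2\E\cG\big(1-R_{12}\,\tau(\omega^1,\omega^2)\big)\Big],$$
where $Y$ has one coordinate and $\cG$ now averages over pairs
$(\sigma,\omega)$. Both terms are nonnegative, so the exceptional
values of $\xi$ in Lemma \ref{reduce} may be dropped. By Lemma
\ref{facts}(a), $\tau(\omega^1,\omega^2)$ has law $\mu_{\gamma/K}$.
For any coupling of $R\sim\mu_\zeta$ and $\tau\sim\mu_{\gamma/K}$,
$$\E(1-R\tau)=\iint\big(1-\mathbb P(R>t,\tau>r)\big)\,dt\,dr
\geq\iint\max\{\zeta(t),\gamma(r)/K\}\,dt\,dr.$$
Note also that $V_{K^2}(\zeta)=KV_K(K\zeta)$. Lemmas \ref{reduce},
\ref{quad} and \ref{rearr} therefore give, uniformly in $\theta$,
\begin{align*}
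F'(\theta)&\geq\frac K2\inf_\zeta\Big\{-2\alpha V_K(K\zeta)
+\iint\max\{K\zeta(t),\gamma(r)\}\,dt\,dr\Big\}-o(1)\\
&\geq K\cS_\alpha(\gamma)-\tfrac12-o(1).
\end{align*}
At $\theta=1$ there are no rows, and Lemma \ref{facts}(a) gives
$F(1)\leq\log(3\beta)+Kw_\gamma(T_n)/n+o(1)$. Hence
$F(0)\leq\log(3K^2)+\frac12-K\epsilon+o(1)\leq-1$ for large $K$ and $n$.

At $\theta=0$, removing the perturbation and replacing the Poisson
number of rows by $m$ changes $F$ by $o(1)$. A sum is at least its
largest term, so
$$\E\min_{\sigma\in\Sigma}\|A\sigma\|_2^2\geq(2-o(1))\,n^2/K^2.$$
The function $\min_\Sigma\|A\sigma\|_2$ is $\sqrt n$-Lipschitz in $A$.
Except with exponentially small probability, it therefore exceeds
$n/K$, and $\|A\|\leq3\sqrt n$. On this event
$\inf_{T_n}\|Ah\|_2\geq n/K-3n/K^2$. Taking $K\geq6$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{capture}]
Fix $\beta\geq1$, to be chosen at the end in terms of $\epsilon$. The
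profiles bounded by $\beta$ form a totally bounded subset of $L^1$. By
\eqref{lip}, for all large $L\geq\beta$ they all satisfy
$w_\gamma(T_L)\geq L(\cS_\alpha(\gamma)-1/(2\beta))$. Fix such an $L$.

Let $\Sigma\subset T_L$ be a $\nu\sqrt L$-net, where
$\nu=1/(8\beta^2)$, with $|\Sigma|\leq(24\beta^2)^L$. Pointwise,
$$\sup_{h\in T_L}\la x,h\ra\leq
(1-\nu)\max_{u\in\Sigma}\la x,u\ra+2\nu\sqrt L\|x\|_2.$$
Convexity of $\cE_\gamma$ and \eqref{lip} give
$w_\gamma(T_L)\leq w_\gamma(\Sigma)+2\nu L(1+\beta)$. Thus
\begin{equation}\label{net}
w_\gamma(\Sigma)\geq L\big(\cS_\alpha(\gamma)-1/\beta\big)
\qquad\mbox{for all profiles }\gamma\leq\beta.
\end{equation}

We add the $N$ blocks one at a time, keeping the coefficient $\beta/n$
fixed. For $j\leq N$, put $n_j=jL$, $m_j=\lfloor\alpha n_j\rfloor$ and
$\beta_j=\beta j/N$. Let $A_j$ be a standard Gaussian $m_j\times n_j$
matrix, and set
$$F_j=\E_\xi\E\log\sum_{\sigma\in\Sigma^j}
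\exp\Big(-\frac\beta{2n}\|A_j\sigma\|_2^2+P_{n_j}(\sigma)\Big).$$
Below, $o(1)$ refers to $j\to\infty$, uniformly in $N>j$.

Write a point of $\Sigma^{j+1}$ as $(\sigma,u)$ with $u\in\Sigma$. The
covariances of $P_{n_{j+1}}(\sigma,u)$ and $P_{n_j}(\sigma)$ differ by
$O(j^{-1/3})$. By Gaussian interpolation, replacing the first by the
second changes $F_{j+1}$ by $o(1)$. Let $G$ consist of the last $L$
columns of $A_{j+1}$, and let $M=(G^*G/n_j)^{1/2}$. Apply an orthogonal
map, depending only on $G$, that takes $G$ to
$\binom{-\sqrt{n_j}M}{0}$. The other columns remain standard Gaussian
and independent of $G$. Hence
$$\frac\beta n\|A_{j+1}(\sigma,u)\|_2^2
=\frac\beta n\|A'\sigma\|_2^2+\beta_j\|Y(\sigma)-Mu\|_2^2,$$
where $A'$ has $m_{j+1}-L$ rows, $Y$ has $L$ coordinates, and $A',Y,M$
are independent. The matrix $A_j$ may also be obtained from $A'$, by
adding $L'=L-(m_{j+1}-m_j)$ rows. Here $0\leq L'\leq L$ and
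$|L'-(1-\alpha)L|\leq1$.

Let $\cG$ be the average on $\Sigma^j$ corresponding to
$H(\sigma)=-\beta\|A'\sigma\|_2^2/(2n)$. Its normalizing sum cancels in
the difference $F_{j+1}-F_j$, which equals
\begin{equation}\label{incr}
\E_\xi\Big[\E\log\cG\Big(\sum_{u\in\Sigma}e^{-\beta_j\|Y-Mu\|_2^2/2}\Big)
-\E\log\cG\Big(e^{-\beta_j\|Y'\|_2^2/2}\Big)\Big]+o(1),
\end{equation}
where $Y'$ has $L'$ coordinates.

With $\sqrt\alpha I$ in place of $M$, each expectation in the bracket
is convex and nonincreasing in the displayed parameter $\beta_j$, for
fixed $\cG$, and has slope at least $-L$ at zero. It is therefore
$L$-Lipschitz, and the same holds for cascades. For $\eta>0$,
$$\|Y-Mu\|_2^2\leq(1+\eta)\|Y-\sqrt\alpha u\|_2^2
+(1+\eta^{-1})L\|M-\sqrt\alpha I\|^2.$$
Since $\E\|M-\sqrt\alpha I\|^2\to0$, replacing $M$ by $\sqrt\alpha I$
gives a lower bound for \eqref{incr}, up to $o(1)$.

The Poincar\'e inequality gives the variance bound in Lemma
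\ref{reduce}, in dimension $n_j$, as before. By the Lipschitz property,
a finite grid of parameters makes \eqref{cav} uniform over
$\beta_j\in[0,\beta]$. The bracket is at least $-\beta L$ by Jensen's
inequality, so the exceptional values of $\xi$ cost $o(1)$. For the
other values, both terms are approximated using the same profile
$\zeta$. By Lemma \ref{quad} and \eqref{net}, the bracket is at least
$$\big((1-\alpha)L-L'\big)V_{\beta_j}(\zeta)-L-o(1)
\geq-\frac\beta2-L-o(1).$$
Thus $F_{j+1}-F_j\geq-2L$ for $j\geq j_0$, where $j_0$ does not depend
on $N$. As $F_{j_0}\geq-\beta m_{j_0}/2$, we get $F_N\geq-2n-O(1)$.

Remove the perturbation, and bound the sum by $|\Sigma|^N$ times its
largest term. This gives, as $N\to\infty$,
$$\E\min_{\sigma\in\Sigma^N}\|A_N\sigma\|_2^2
\leq\frac{2n^2}\beta\big(\log(24\beta^2)+2+o(1)\big).$$
Deleting rows does not increase the left side, and adding $o(n)$
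independent rows increases it by $o(n^2)$. So the bound holds for $A$
too. Choose $\beta$ so that it is less than $\epsilon^2n^2/4$. Gaussian
concentration finishes the proof.
\end{proof}

\section{Recovery of a random signal via $l_q$ minimization}
In this section we prove Theorem \ref{random}. The vectors $h$ with
$\|f+h\|_q\leq\|f\|_q$ do not form a cone, so we treat each radius
separately. For $r>0$, take $n_0=1$ and
$$\phi_r(X,h)=|X+rh|^q-|X|^q.$$
Then $W_{\phi_r}=W_r$, and (H1) holds. Condition (H2) holds with
$h=-\mathrm{sign}(X)\min(|X|/r,1/2)$.

\subsection{Excluding small and large radii}
\begin{lemma}[Bounding the radius]\label{radius}
Let $0<q<1$ and $\alpha>\rho$. There are $0<r_0<r_1$ such that, with
probability tending to one, the conditions $h\in\Sp_n\cap\ker A$, $r>0$
and $\|f+rh\|_q\leq\|f\|_q$ imply $r_0\leq r\leq r_1$.
\end{lemma}

\begin{proof}
Let $\Omega=\supp f$ and $0<c_0<1$. Consider $h\in\Sp_n$ with
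$\|h_{\Omega^c}\|_q^q\leq c_0n$. The inequality
$|t|\leq c_0^{-1/2}|t|^q+c_0^{1/2}t^2$ gives
$\|h_{\Omega^c}\|_1\leq2\sqrt{c_0}\,n$. For any $M>0$,
$$\la g,h\ra\leq\sqrt n\,\|g_\Omega\|_2+2M\sqrt{c_0}\,n
+\sqrt n\Big(\sum_ig_i^2\mathbf 1_{|g_i|>M}\Big)^{1/2}.$$
Take $M$ large and then $c_0$ small. Since $|\Omega|/n\to\rho<\alpha$,
these vectors form a set of Gaussian width at most $(\sqrt\alpha-c)n$.
By Gordon's theorem \cite{G88}, or Theorem \ref{escape} with a small
constant profile, $\ker A$ misses this set. Therefore $h$ and $r$ as in
the statement satisfy
\begin{equation}\label{rad}
c_0r^qn\leq r^q\|h_{\Omega^c}\|_q^q
\leq\sum_{i\in\Omega}\big(|f_i|^q-|f_i+rh_i|^q\big).
\end{equation}
With probability tending to one, the right side is at most
$2n\E|X|^q$. This bounds $r$ from above.

Each summand in \eqref{rad} is at most
$\min(r^q|h_i|^q,\ r|f_i|^{q-1}|h_i|)$. Choose $t>0$ so small that
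$\mathbb P(0<|X|\leq t)^{1-q/2}<c_0/2$. By H\"older's inequality and
the law of large numbers, the indices with $|f_i|\leq t$ contribute at
most $c_0r^qn/2$. The others contribute at most $rt^{q-1}n$. Hence
$r^{1-q}\geq c_0t^{1-q}/2$, which bounds $r$ from below.
\end{proof}

\subsection{Proof of Theorem \ref{random}}
Let $\alpha>\alpha_{q,X}$. For each $r>0$, Lemma \ref{sep}(i) gives
$\epsilon_r>0$ such that, with probability tending to one,
$$\|f+rh\|_q^q-\|f\|_q^q>\epsilon_rn
\qquad\mbox{for all }h\in\Sp_n\cap\ker A.$$
Since $\|h\|_q^q\leq n$ on $\Sp_n$, the left side stays positive when
$r$ is replaced by $r'$ with $|r-r'|^q<\epsilon_r$. Finitely many of
these intervals cover $[r_0,r_1]$. Together with Lemma \ref{radius},
this shows that $f$ is the unique solution.

Let $\alpha<\alpha_{q,X}$. If $\alpha<\alpha^*(W_r)$ for some $r$,
Lemma \ref{sep}(ii) gives $h\in\ker A$ with $\|f+rh\|_q<\|f\|_q$.
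Otherwise $\alpha<\rho$, and with probability tending to one $\ker A$
contains a nonzero $h$ supported in $\supp f$. The function
$t\mapsto\|f+th\|_q^q$ is strictly concave near zero, so it has no
minimum there. In both cases $f$ is not a solution. \qed

\section{Discussion}
We have located the transition between success and failure of $(P_q)$
with Gaussian measurements, both for all sparse signals and for a
random signal. The formulas contain no limit in the dimension. For an
orthonormal basis, a profile with $k$ steps is evaluated by $k$
successive one dimensional Gaussian convolutions, and every such
evaluation in \eqref{strong} yields a valid sufficient condition.

Some questions remain open. We have not described the optimal profile,
or decided whether finitely many steps attain the infimum. For frames
without block structure we proved only the sufficient condition of
Corollary \ref{frames}, since the converse uses product sets. We have
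not treated the critical ratio itself. Finally, our results concern
global minimizers of $(P_q)$, and make no claim about computing them
efficiently when $q<1$.

\end{document}
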